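\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The range of validity of the Leray-Lions existence theorem\\
under general growth conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the Leray-Lions existence theorem for $\dv a(x,u,Du)=b$ survives the loss of natural growth. The field $a$ is coercive and strictly monotone in the gradient, and is only measurable in $x$ and continuous in $u$. For a single equation, no restriction on the growth in the gradient is needed. For systems with $p,q$-growth in $\mathbb{R}^n$, the theorem holds if and only if $\frac1p-\frac1q\leq\frac1{n-1}$: for every other pair of exponents we construct a system with no weak solution. Systems with radial or orthotropic structure, such as the $p(x,u)$-Laplace system, are solvable with no relation between the exponents.
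\end{abstract}

\section{Introduction}

The theorem proved by Leray and Lions \cite{LL} in 1965 is the basic existence result for the Dirichlet problem
\begin{equation}
\left\{
\begin{array}{ll}
\dv a(x,u,Du)=b(x,u,Du) & \text{in }\Omega,\\
u=0 & \text{on }\partial\Omega.
\end{array}
\right. \label{D}
\end{equation}
Here $\Omega\subset\mathbb{R}^n$ is open and bounded, $n\geq2$, the unknown $u$ has $N\geq1$ components, and the divergence acts on each row. The maps $a(x,u,\xi)\in\mathbb{R}^{N\times n}$ and $b(x,u,\xi)\in\mathbb{R}^N$ are \textit{Carath\'eodory} maps: measurable in $x$ and continuous in $(u,\xi)\in\mathbb{R}^N\times\mathbb{R}^{N\times n}$. A dot denotes the scalar product, and $p'=\frac p{p-1}$.

Three assumptions enter, each for a.e.\ $x$ and all values of the other variables. The first is \textit{monotonicity},
\begin{equation}
\big(a(x,u,\xi)-a(x,u,\eta)\big)\cdot(\xi-\eta)>0\qquad\text{if }\xi\neq\eta. \label{mon}
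\end{equation}
The second is \textit{coercivity}: for some $1\leq\theta<p$, $m,M>0$ and $0\leq k\in L^1(\Omega)$,
\begin{equation}
\begin{aligned}
a(x,u,\xi)\cdot\xi&\geq m|\xi|^p-M|u|^\theta-k(x),\\
|b(x,u,\xi)|&\leq M(|u|+|\xi|)^{\theta-1}+k(x)^{1/p'}.
\end{aligned} \label{coer}
\end{equation}
The third is \textit{natural growth},
\begin{equation}
|a(x,u,\xi)|\leq M\big(|\xi|^{p-1}+|u|^{p-1}+k(x)^{1/p'}\big). \label{nat}
\end{equation}

\begin{theorem}[{Leray-Lions \cite{LL}; see also \cite[Chapter 2]{Lions}}]\label{thLL}
Under (\ref{mon})--(\ref{nat}) there is $u\in W_0^{1,p}(\Omega;\mathbb{R}^N)$ such that
\begin{equation}
\int_\Omega a(x,u,Du)\cdot D\varphi+b(x,u,Du)\cdot\varphi\,dx=0 \label{weak}
\end{equation}
for all $\varphi\in W_0^{1,p}(\Omega;\mathbb{R}^N)$.
\end{theorem}

The strength of this theorem is that it allows dependence on $u$, which destroys the monotonicity of the differential operator. Its limitation is (\ref{nat}). This condition fails in general for the following fields, where $\xi_i$ and $a^i$ denote the $i$-th columns:
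\begin{align}
&\textit{variable exponent:} && a=|\xi|^{p(x,u)-2}\xi; \label{ex1}\\
&\textit{double phase:} && a=\big(|\xi|^{p-2}+c(x,u)|\xi|^{q-2}\big)\xi; \label{ex2}\\
&\textit{exponential:} && a=e^{c(x,u)|\xi|^2}\xi; \label{ex3}\\
&\textit{anisotropic:} && a^i=|\xi_i|^{p_i(x,u)-2}\xi_i. \label{ex4}
\end{align}
In these examples $c\geq0$ and the exponents are bounded Carath\'eodory functions, and the exponents stay away from $1$. It is natural to ask how much of (\ref{nat}) is needed for existence.

\bigskip

One approach is to replace $W^{1,p}$ by a space adapted to $a$. This goes back to Gossez \cite{Gossez} for Orlicz spaces and has been developed in Musielak-Orlicz spaces \cite{BGKS,CGSW}. It uses a doubling condition or some regularity in $x$, and the space has to be fixed before $u$ is known. For convex functionals, the Euler-Lagrange equation has been derived without upper growth conditions \cite{DM,KK}. When the growth itself depends on $u$, much less is known. For instance, (\ref{ex1}) with $N=1$ is solved in \cite{CO} when the exponent stays above $n$; see also \cite{ABO}.

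A second approach assumes $p$-coercivity and $q$-growth with $q$ close to $p$, following Marcellini \cite{Ma}. Cupini, Marcellini and Mascolo \cite{CMM} set the problem of extending Theorem \ref{thLL} to general growth with explicit dependence on $(x,u)$. For $N=1$, locally Lipschitz fields and $q/p<1+1/n$, they obtained locally Lipschitz solutions. For measurable fields, the div-curl lemmas of Zhikov and Pastukhova \cite{Zh09,ZP} and of Briane and Casado-D\'{\i}az \cite{BC} allow the passage to the limit in approximating problems when $\frac1p-\frac1q<\frac1{n-1}$. To our knowledge it was not known whether any such restriction is necessary for existence.

In this paper we answer this question, and the answer is different for equations and for systems. For $N=1$, natural growth can be replaced by local boundedness of $a$. For systems with $p,q$-growth, the Leray-Lions theorem holds \textit{if and only if}
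\begin{equation}
\frac1p-\frac1q\leq\frac1{n-1}. \label{gap}
\end{equation}
When (\ref{gap}) fails, we construct a strictly monotone and coercive system, with $b=0$, that has no weak solution at all. We also give a pointwise structural condition under which systems need no growth restriction. It covers all of (\ref{ex1})--(\ref{ex4}).

The results are stated in Section \ref{S2}. Existence is proved in Section \ref{S3} and nonexistence in Section \ref{S4}. The construction rests on the following mechanism. Beyond (\ref{gap}), a fixed amount of energy can be carried across $\Omega$ along thin tubes at vanishing cost. We use this energy to sustain oscillations of the gradient. The result is a convergent sequence of monotone systems whose solutions do not converge to a solution. The dependence on $u$ then lets us encode the whole sequence in a single system.

\section{Existence and nonexistence under general growth}\label{S2}

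We keep (\ref{mon}) and (\ref{coer}). In place of (\ref{nat}) we assume that for every $R>0$ there are $M_R\geq0$ and $0\leq k_R\in L^1(\Omega)$ with
\begin{equation}
R\,|a(x,u,\xi)|\leq|a(x,u,\xi)\cdot\xi|+|\xi|^p+M_R|u|^p+k_R(x). \label{loc}
\end{equation}
This places no restriction on the growth as $|\xi|\to\infty$. It holds as soon as, for every $R$,
\[
\sup_{|\xi|\leq R}|a(x,u,\xi)|\leq h_R(x)+C_R|u|^{p-1}\qquad\text{with }h_R\in L^{p'}(\Omega).
\]
Indeed, (\ref{mon}) with $\eta=Ra/|a|$ gives $R|a|\leq a\cdot\xi+|a(x,u,\eta)|(R+|\xi|)$, and Young's inequality applies.

For $p\leq q<\infty$, we say that $a$ has \textit{$p,q$-growth} if, in addition to (\ref{coer}),
\begin{equation}
|a(x,u,\xi)|^{q'}\leq M\big(|a(x,u,\xi)\cdot\xi|+|\xi|^p+|u|^p+k(x)\big). \label{pq}
\end{equation}
This implies both (\ref{loc}) and the bound (\ref{nat}) with $q$ in place of $p$, after a change of $M$ and $k$. For $q=p$ it is equivalent to (\ref{nat}). It holds for $a=D_\xi f$ whenever $f$ is convex in $\xi$ and $0\leq f\leq C(1+|\xi|^q)$.

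Finally, we say that $a$ is \textit{pointwise isotropic} if the following holds for a.e.\ $x$ and every $u$. There is $C=C(x,u)\geq1$, and for every large $t$ there is an invertible $n\times n$ matrix $Q_t=Q_t(x,u)$, such that
\begin{equation}
t\,|\xi Q_t|+|a(x,u,\xi)Q_t^{-T}|\leq C\big(t+|a(x,u,\xi)\cdot\xi|\big)\qquad\forall\,\xi. \label{iso}
\end{equation}
Here $Q^{-T}$ is the inverse transpose. No uniformity in $(x,u)$ is required. Every radial field $a=g(x,u,|\xi|)\xi$ satisfying (\ref{mon}) is pointwise isotropic: take $Q_t=\lambda^{-1}I$, where $g(x,u,\lambda)\lambda^2=t$. So is (\ref{ex4}), with $Q_t=\mathrm{diag}(t^{-1/p_i})$.

A \textit{weak solution} of (\ref{D}) is a function $u\in W_0^{1,p}(\Omega;\mathbb{R}^N)$ with $a(x,u,Du)\in L^1_{\mathrm{loc}}(\Omega)$ that satisfies (\ref{weak}) for all $\varphi\in C_c^\infty(\Omega;\mathbb{R}^N)$.

\begin{theorem}\label{thE}
Assume (\ref{mon}), (\ref{coer}), (\ref{loc}) and one of the following conditions:
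\begin{itemize}
\item[(i)] $N=1$;
\item[(ii)] $a$ has $p,q$-growth and $\frac1p-\frac1q\leq\frac1{n-1}$;
\item[(iii)] $a$ is pointwise isotropic.
\end{itemize}
Then (\ref{D}) has a weak solution $u$. Moreover $a(x,u,Du)$ and $a(x,u,Du)\cdot Du$ belong to $L^1(\Omega)$, and
\begin{equation}
\int_\Omega a(x,u,Du)\cdot Du+b(x,u,Du)\cdot u\,dx\leq0. \label{energy}
\end{equation}
\end{theorem}

\begin{theorem}\label{thN}
Let $1<p<q<\infty$ with $\frac1p-\frac1q>\frac1{n-1}$, let $N\geq8n+7$, and let $\Omega$ be the unit ball. There is a Carath\'eodory field $a(x,u,\xi)$, the gradient of a strictly convex function of $\xi$, such that
\begin{equation}
a(x,u,\xi)\cdot\xi\geq m\big(|\xi|^p+|a(x,u,\xi)|^{q'}\big)-M \label{class}
\end{equation}
for constants $m,M>0$, and such that (\ref{D}) with $b=0$ has no weak solution.
\end{theorem}

The field in Theorem \ref{thN} satisfies (\ref{mon}), and it satisfies (\ref{coer}) and (\ref{pq}) with a constant function $k$. In particular $|a|\leq C(1+|\xi|)^{q-1}$. The two theorems therefore decide the validity of the Leray-Lions theorem for every pair $p\leq q$.

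\begin{remark}
With the strict inequality, case (ii) is essentially a consequence of \cite{Zh09,ZP,BC}. What we add there is the limiting case and the optimality. The same threshold governs the local boundedness of scalar minimizers \cite{HS}, although by (i) it plays no role in existence for scalar equations. In contrast with \cite{CMM}, we make no claim that $u\in W^{1,q}_{\mathrm{loc}}$. With rough dependence on $x$ this can fail even for minimizers \cite{ELM}. The number $8n+7$ has not been optimized, and we do not know the least $N\geq2$ for which existence can fail.
\end{remark}

\section{Proof of Theorem \ref{thE}}\label{S3}

We construct approximate solutions $u_j$ in Steps 1 and 2. In Step 3 we reduce the theorem to the convergence in measure of $Du_j$. This convergence is proved in Steps 4, 5 and 6 for the three cases. As in \cite{DHM}, we express it through a Young measure. We write
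\[
a_j:=a(x,u_j,Du_j),\qquad b_j:=b(x,u_j,Du_j).
\]

\begin{lemma}\label{young}
Let $u_j\rightharpoonup u$ in $W_0^{1,p}(\Omega;\mathbb{R}^N)$, with $a_j\cdot Du_j$ bounded in $L^1(\Omega)$. Then $a_j$ and the negative parts of $a_j\cdot Du_j$ are equi-integrable. Along a subsequence, there are probability measures $\nu_x$ with barycentre $Du(x)$ such that
\begin{equation}
\int_\Omega\langle H\rangle\,dx\leq\liminf_{j\to\infty}\int_\Omega H(x,u_j,Du_j)\,dx,\quad
\langle H\rangle(x):=\int H(x,u(x),\xi)\,d\nu_x(\xi), \label{lsc}
\end{equation}
for every Carath\'eodory $H$ for which the negative parts of $H(x,u_j,Du_j)$ are equi-integrable. The functions $\langle|a|\rangle$ and $\langle|a\cdot\xi|\rangle$ are integrable, and
\[
V:=\langle a\cdot(\xi-Du)\rangle\geq0\qquad\text{a.e. in }\Omega.
\]
If $V=0$ a.e., then $Du_j\to Du$ in measure.
\end{lemma}

\begin{proof}
By Rellich's theorem $u_j\to u$ in $L^p$. By (\ref{loc}), for every measurable $E\subset\Omega$,
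\[
\int_E|a_j|\,dx\leq\frac CR+\frac1R\int_E M_R|u_j|^p+k_R\,dx,
\]
with $C$ independent of $R$. Hence $a_j$ is equi-integrable. The negative parts of $a_j\cdot Du_j$ are controlled by (\ref{coer}). The existence of $\nu_x$ and (\ref{lsc}) are the fundamental theorem on Young measures \cite[Section 3]{Mu}, and the integrability statements follow from (\ref{lsc}). Finally
\[
V(x)=\int\big(a(x,u,\xi)-a(x,u,Du)\big)\cdot(\xi-Du)\,d\nu_x(\xi).
\]
By (\ref{mon}) this is nonnegative, and it vanishes only if $\nu_x$ is the Dirac mass at $Du(x)$. If this happens for a.e.\ $x$, then $Du_j\to Du$ in measure.
\end{proof}

\medskip

If $H(x,u_j,Du_j)$ is equi-integrable, we can apply (\ref{lsc}) to $\pm H$ and obtain convergence of the integrals. The next lemma selects good spheres, a device used in \cite{FM,Zh09,BC,BS}.

\begin{lemma}\label{cut}
Assume (\ref{gap}), and let $v\in W^{1,p}(B_{2r})$ and $\sigma\in L^{q'}(B_{2r})$. There is a Lipschitz function $0\leq\zeta\leq1$, equal to $1$ on $B_r$ and to $0$ outside $B_{2r}$, such that
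\[
\int|\sigma||v||D\zeta|\,dx\leq Cr^n\Big(r^{-n}\int_{B_{2r}}|Dv|^p+r^{-p}|v|^p+|\sigma|^{q'}dx\Big)^{\frac1p+\frac1{q'}},
\]
where $C$ is independent of $v$, $\sigma$ and $r$.
\end{lemma}

\begin{proof}
By scaling we take $r=1$. Let $I$ be the integral on the right. The set $T$ of radii $t\in(1,2)$ for which the same integrand has integral at most $2I$ over $\partial B_t$ satisfies $|T|\geq\frac12$. Under (\ref{gap}), $W^{1,p}(\partial B_t)$ embeds in $L^q(\partial B_t)$. So H\"older's inequality gives $\int_{\partial B_t}|\sigma||v|\leq CI^{1/p+1/q'}$ for a.e.\ $t\in T$. Take $\zeta(x)=|T\cap(|x|,\infty)|/|T|$.
\end{proof}

\medbreak
\textit{Step 1:} Approximation in cases (i) and (iii). In the spirit of \cite{HaS}, let
\[
K_j=\{v\in W_0^{1,p}(\Omega;\mathbb{R}^N):|Dv|\leq j\text{ a.e.}\}.
\]
We claim that there is $u_j\in K_j$ with
\begin{equation}
\int_\Omega a_j\cdot(Dv-Du_j)+b_j\cdot(v-u_j)\,dx\geq0\qquad\forall\,v\in K_j. \label{VI}
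\end{equation}
The set $K_j$ is compact for uniform convergence. By (\ref{coer}) and by (\ref{loc}) with $R=2j$, the functions $a(x,v,Dv)$ and $b(x,v,Dv)$, $v\in K_j$, have a common integrable majorant.

Let $C_l$ be the convex hull of the first $l$ terms of a sequence that is dense in $K_j$ for the $W^{1,p}$ norm. The Hartman-Stampacchia lemma \cite{HaS} states that a variational inequality for a continuous map on a finite-dimensional compact convex set has a solution. So the analogue of (\ref{VI}) on $C_l$ has a solution $w_l$. Along a subsequence $w_l\to w\in K_j$, uniformly and weakly in $W^{1,p}$. Testing with $v_l\in C_l$ such that $v_l\to w$ in $W^{1,p}$, we get
\[
\limsup_{l\to\infty}\int_\Omega a(x,w_l,Dw_l)\cdot(Dw_l-Dw)\,dx\leq0.
\]
By Lemma \ref{young}, $Dw_l\to Dw$ in measure. Dominated convergence and density give (\ref{VI}) for $u_j:=w$.

\medbreak
\textit{Step 2:} Approximation in case (ii). Here we regularize in the same way as \cite{CMM}. The field $a+j^{-1}|\xi|^{q-2}\xi$ satisfies the assumptions of Theorem \ref{thLL} with exponent $q$. Hence there is $u_j\in W_0^{1,q}(\Omega;\mathbb{R}^N)$ with
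\begin{equation}
\int_\Omega\sigma_j\cdot D\varphi+b_j\cdot\varphi\,dx=0,\qquad\sigma_j:=a_j+j^{-1}|Du_j|^{q-2}Du_j, \label{reg}
\end{equation}
for all $\varphi\in W_0^{1,q}(\Omega;\mathbb{R}^N)$.

\medbreak
\textit{Step 3:} Uniform estimates and passage to the limit. Taking $v=0$ in (\ref{VI}), or $\varphi=u_j$ in (\ref{reg}), we find
\begin{equation}
\int_\Omega a_j\cdot Du_j+b_j\cdot u_j\,dx\leq0. \label{enj}
\end{equation}
By (\ref{coer}) and Poincar\'e's inequality, $u_j$ is bounded in $W_0^{1,p}$, $b_j$ in $L^{p'}$, and $a_j\cdot Du_j$ in $L^1$. In case (ii), $j^{-1}\int_\Omega|Du_j|^q\,dx$ is also bounded. Hence in that case $\sigma_j-a_j\to0$ in $L^{q'}$, and $\sigma_j$ is bounded in $L^{q'}$ by (\ref{pq}).

In every case there is $\varepsilon_j\to0$ such that, for all Lipschitz $\varphi$ with compact support in $\Omega$,
\begin{equation}
\Big|\int_\Omega a_j\cdot D\varphi+b_j\cdot\varphi\,dx\Big|\leq\varepsilon_j\|D\varphi\|_{L^\infty}. \label{res}
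\end{equation}
In case (ii) this follows from (\ref{reg}). Otherwise take $v=\pm j\varphi/\|D\varphi\|_{L^\infty}$ in (\ref{VI}).

We pass to a subsequence with $u_j\rightharpoonup u$ for which Lemma \ref{young} holds. Suppose that $V=0$ a.e. Then, along a further subsequence, $u_j$ and $Du_j$ converge a.e. By Vitali's theorem $a_j\to a(x,u,Du)$ in $L^1$, and $b_j\rightharpoonup b(x,u,Du)$ in $L^{p'}$. So (\ref{res}) gives (\ref{weak}). By Fatou's lemma, (\ref{enj}) gives (\ref{energy}) and the integrability of $a(x,u,Du)\cdot Du$. It remains to prove that $V=0$ a.e.

\medbreak
\textit{Step 4:} Case (i). We use truncations, as in \cite{BM}, but centred at a smooth function $\phi\in C_c^1(\Omega)$. Let $\eta(t)=(1-|t|)^+$ and $T(t)=\int_0^t\eta(t'/\delta)\,dt'$, so that $|T|\leq\delta$. The gradient of $v=u_j-T(u_j-\phi)$ is a convex combination of $Du_j$ and $D\phi$. Thus $v\in K_j$ for large $j$, and (\ref{VI}) gives
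\[
\int_\Omega\eta\Big(\frac{u_j-\phi}\delta\Big)\,a_j\cdot(Du_j-D\phi)\,dx\leq\delta\|b_j\|_{L^1}\leq C\delta.
\]
The negative parts of the integrands are equi-integrable. By (\ref{lsc}),
\[
\int_\Omega\eta\Big(\frac{u-\phi}\delta\Big)\langle a\cdot(\xi-D\phi)\rangle\,dx\leq C\delta.
\]
Let $\delta\to0$. Since $Du=D\phi$ a.e.\ on $\{u=\phi\}$, we get $\int_{\{u=\phi\}}V\,dx\leq0$. By the Lusin-type theorem for Sobolev functions \cite[Section 6.6]{EG}, we can choose $\phi$ so that $\{u\neq\phi\}$ has arbitrarily small measure. Hence $V=0$ a.e.

\medbreak
\textit{Step 5:} Case (ii). Along a subsequence, the functions
\[
E_j=1+k+|u_j|^p+|Du_j|^p+|\sigma_j|^{q'}+|b_j|^{p'}
\]
converge weakly$^*$ to a finite measure $\mu$. Almost every $x_0\in\Omega$ is a Lebesgue point of $\langle a\rangle$ and $\langle a\cdot\xi\rangle$ and, for some number $\mu_0$, satisfies
\[
|\mu-\mu_0\mathcal{L}^n|(B_\rho)=o(\rho^n),\qquad\int_{B_\rho}|u-\ell|^p\,dx=o(\rho^{n+p});
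\]
see \cite{EG}. Here $B_\rho=B_\rho(x_0)$ and $\ell(x)=u(x_0)+Du(x_0)(x-x_0)$. Fix such a point. The constants below may depend on $x_0$, but not on $\delta$, $\rho$ or $j$.

Fix $\delta\in(0,\frac14)$ and put $r=\delta\rho$. Cover $\partial B_\rho$ by at most $C\delta^{1-n}$ open balls $B_r(y_i)$ with centres on $\partial B_\rho$. If $\rho$ is small enough, depending on $\delta$, then
\[
\mu\big(\overline{B_{2r}(y_i)}\big)\leq Cr^n\quad\text{for all }i,\qquad\int_{B_{2\rho}}|u-\ell|^p\,dx\leq r^{n+p}.
\]
Let $\zeta_{ij}$ be given by Lemma \ref{cut} for $u_j-\ell$ and $\sigma_j$ on $B_{2r}(y_i)$. Set $\zeta_j=\max\{\mathbf{1}_{B_\rho},\max_i\zeta_{ij}\}$. This function is Lipschitz, because $\max_i\zeta_{ij}=1$ near $\partial B_\rho$. Moreover
\[
\limsup_{j\to\infty}\int|\sigma_j||u_j-\ell||D\zeta_j|\,dx\leq C\delta^{1-n}r^n=C\delta\rho^n.
\]
We test (\ref{reg}) with $\zeta_j(u_j-\ell)$. Outside $B_\rho$ we use the bound $\sigma_j\cdot(Du_j-D\ell)\geq-CE_j$, which follows from (\ref{coer}). This gives
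\begin{align*}
\int_{B_\rho}\sigma_j\cdot(Du_j-D\ell)\,dx\leq{}&C\sum_i\int_{B_{2r}(y_i)}E_j\,dx+\int|\sigma_j||u_j-\ell||D\zeta_j|\,dx\\
&+\int_{B_{2\rho}}|b_j||u_j-\ell|\,dx.
\end{align*}
The upper limit of the right hand side is at most $C\delta\rho^n+C\rho^{n+1}$. On the left we have $\sigma_j\cdot Du_j\geq a_j\cdot Du_j$ and $\sigma_j-a_j\to0$ in $L^1$. So (\ref{lsc}) yields
\[
\int_{B_\rho}\langle a\cdot\xi\rangle-\langle a\rangle\cdot Du(x_0)\,dx\leq C\delta\rho^n+C\rho^{n+1}.
\]
Dividing by $|B_\rho|$ and letting $\rho\to0$, we get $V(x_0)\leq C\delta$. Since $\delta$ is arbitrary, $V(x_0)=0$.

\medbreak
\textit{Step 6:} Case (iii). We use Lipschitz truncation in the form of \cite[Proposition A.1]{FJM}. If $B$ is a ball and $w\in W^{1,1}(B;\mathbb{R}^N)$, there is a Lipschitz map $v$ with
\[
|Dv|\leq c,\qquad|\{v\neq w\}|\leq c\int_{\{|Dw|>2\}}|Dw|\,dx.
\]
In this step $c$ depends only on $n$ and $N$.

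Fix an invertible matrix $Q$, a number $\Gamma>0$ and an ellipsoid $G=x_0+rQB_1\subset\subset\Omega$. Apply the truncation to $u_j-u$ after the corresponding affine change of variables. Then truncate each component at levels $\pm\delta_j$, where $\delta_j\to0$ so slowly that $|\{|u_j-u|>\delta_j\}|\to0$. We obtain Lipschitz maps $v_j\to0$ uniformly in $G$, with $|Dv_jQ|\leq c$. Put $Z_j=Du_j-Du$ and $\omega_Q(Z)=\min\{1,2/|ZQ|\}$. Then $Dv_j=\omega_Q(Z_j)Z_j$ outside a set $S_j\subset G$ with
\[
|S_j|\leq c\int_G(|Z_jQ|-1)^+dx+o(1).
\]
Let $\zeta\in C_c^\infty(G)$ with $0\leq\zeta\leq1$. By (\ref{res}) with $\varphi=\zeta v_j$, we have $\int\zeta\,a_j\cdot Dv_j\,dx\to0$. Since $|a\cdot Z|\leq|aQ^{-T}||ZQ|$, it follows that
\begin{align*}
\int_G\zeta\,\omega_Q(Z_j)\,a_j\cdot Z_j\,dx&\leq c\int_{S_j}|a_jQ^{-T}|\,dx+o(1)\\
&\leq c\int_G(|a_jQ^{-T}|-\Gamma)^++\Gamma(|Z_jQ|-1)^+dx+o(1).
\end{align*}
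All the integrands are equi-integrable. Let $j\to\infty$, then $\zeta\uparrow\mathbf{1}_G$, and then divide by $|G|$ and let $r\to0$. With $Z=\xi-Du(x)$ we obtain, for a.e.\ $x$,
\begin{equation}
\langle\omega_Q(Z)\,a\cdot Z\rangle\leq c\,\big\langle(|aQ^{-T}|-\Gamma)^++\Gamma(|ZQ|-1)^+\big\rangle. \label{point}
\end{equation}
The exceptional null set can be taken the same for all rational $Q$ and $\Gamma$. By dominated convergence, (\ref{point}) then holds for all $Q$ and $\Gamma$.

We can now choose $Q$ and $\Gamma$ depending on $x$. Put $e(\xi)=|a(x,u(x),\xi)\cdot\xi|$, which is $\nu_x$-integrable. For large $t\geq e(Du(x))$, take $Q=Q_t/(4C)$ and $\Gamma=8C^2t$, with $C$ and $Q_t$ as in (\ref{iso}). Then
\[
|ZQ|-1\leq\frac{e-t}{4t},\qquad|aQ^{-T}|-\Gamma\leq4C^2(e-t).
\]
So the right hand side of (\ref{point}) is at most $6cC^2\langle(e-t)^+\rangle$, which tends to $0$ as $t\to\infty$. Since $\omega_Q(Z)=1$ where $e\leq t$, the left hand side tends to $V(x)$. Thus $V=0$ a.e., and Theorem \ref{thE} is proved.

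\section{Proof of Theorem \ref{thN}}\label{S4}

In this section $\Omega$ is the unit ball. The assumption on the exponents implies $n\geq3$, and it can be written as
\begin{equation}
s<\frac{n-1}n,\qquad\text{where}\quad\frac1s:=\frac1p+\frac1{q'}. \label{s}
\end{equation}
The main part of the proof is the following lemma, which we prove in Steps 1--5. In Steps 6 and 7 we turn it into a system without solutions. The first component of a map $w$ is denoted by $w^1$.

\begin{lemma}[Loss of compactness]\label{loss}
Let $O=B_R(0)$ with $0<R<1$. There are Carath\'eodory fields $A_j(x,\xi)$ on $\Omega\times\mathbb{R}^{(4n+1)\times n}$, for $j\in\mathbb{N}\cup\{\infty\}$, with the following properties. They are gradients of strictly convex functions of $\xi$, they satisfy (\ref{class}) with the same constants, and they coincide for $x\notin O$. Moreover:
\begin{itemize}
\item[(a)] for a.e.\ $x$, $A_j(x,\cdot)\to A_\infty(x,\cdot)$ locally uniformly;
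\item[(b)] there is $\varepsilon_j\to0$ such that $\|w^1\|_{L^1(\Omega)}\leq\varepsilon_j$ for every weak solution $w\in W_0^{1,p}$ of $\dv A_j(x,Dw)=0$;
\item[(c)] no weak solution $w\in W_0^{1,p}$ of $\dv A_\infty(x,Dw)=0$ has $w^1=0$ a.e.\ in $O$.
\end{itemize}
\end{lemma}

We first construct approximate solutions together with their fluxes, and define the fields afterwards. A \textit{pair} $(v,\tau)$ consists of a Lipschitz map $v:\Omega\to\mathbb{R}^d$ with compact support in $O$ and a bounded field $\tau:\Omega\to\mathbb{R}^{d\times n}$ whose rows $\tau^i$ are divergence free. For every pair,
\begin{equation}
\tau\cdot Dv=\dv\sum_iv^i\tau^i. \label{prod}
\end{equation}
We call $\tau\cdot Dv$ the \textit{power} of the pair, and $\mathcal{E}(v,\tau):=|Dv|^p+|\tau|^{q'}$ its \textit{cost}.

Step 1 is a staircase laminate in the sense of Faraco \cite{Fa}. The point singularity of Step 2 is related to Zhikov's examples of the Lavrentiev phenomenon \cite{Zh11}. The concentration on thin tubes in Step 3 is of the kind used by Modena and Sz\'ekelyhidi \cite{MS}.

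\medbreak
\textit{Step 1:} An oscillating scalar pair. For $\xi\in\mathbb{R}^n$ put $\xi_1^-=\max\{-\xi_1,0\}$ and
\[
\alpha(\xi)=|\xi|^{p-2}\xi-(\xi_1^-)^{q-1}e_1.
\]
Fix $\gamma$ with $p-1<\gamma<q-1$. Let $\lambda_0=0$, $\lambda_l=2^l$ for $l\geq1$, and $\mu_l=2^{\gamma l}$ for $l\geq0$. Define $\omega_l>0$ by $\omega_l^{p-1}+\omega_l^{q-1}=\mu_l$. A scalar pair is in the \textit{state} $[\lambda,\mu]$ where $Dv=\lambda e_1$ and $\tau=\mu e_1$. Consider the splittings
\begin{align*}
[\lambda_l,-\mu_l]&\longrightarrow[-\omega_l,-\mu_l],\ [\lambda_{l+1},-\mu_l],\\
[\lambda_{l+1},-\mu_l]&\longrightarrow[\lambda_{l+1},\lambda_{l+1}^{p-1}],\ [\lambda_{l+1},-\mu_{l+1}].
\end{align*}
In each line the state on the left is a convex combination of the two on the right, and the first of these two satisfies $\tau=\alpha(Dv)$. Starting from $[0,-1]$, after $l$ double splittings the only state that violates $\tau=\alpha(Dv)$ is $[\lambda_l,-\mu_l]$. Its weight $\vartheta_l$ is given by
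\[
\vartheta_0=1,\qquad\vartheta_{l+1}=\vartheta_l\,\frac{\lambda_l+\omega_l}{\lambda_{l+1}+\omega_l}\,\frac{\mu_l+\lambda_{l+1}^{p-1}}{\mu_{l+1}+\lambda_{l+1}^{p-1}}.
\]
Put $P_l=\vartheta_l\lambda_l\mu_l$. For $l\geq1$,
\[
1\leq\frac{P_{l+1}}{P_l}\leq\Big(1+\frac{\mu_l^{1/(q-1)}}{\lambda_l}\Big)\Big(1+\frac{\lambda_{l+1}^{p-1}}{\mu_l}\Big).
\]
Both fractions on the right decay geometrically, by the choice of $\gamma$. Hence
\begin{equation}
P_l\to P\in(0,\infty),\qquad
\vartheta_l(\lambda_l^p+\mu_l^{q'})=P_l\Big(\frac{\lambda_l^{p-1}}{\mu_l}+\frac{\mu_l^{1/(q-1)}}{\lambda_l}\Big)\to0. \label{stair}
\end{equation}
We set $\Pi=P|O|$.

Each splitting can be realized on an open set where the state is constant. Let $h$ be a periodic piecewise affine function whose two slopes are the two increments of the splitting. Let $0\leq\chi\leq1$ be a smooth function with compact support in the open set, equal to $1$ on most of it. For the first splitting, add $\delta\chi(x)h(x_1/\delta)$ to $v$. For the second, add $\beta_{x_2}e_1-\beta_{x_1}e_2$ to $\tau$, where $\beta=\delta\chi(x)h(x_2/\delta)$. For small $\delta$, the two new states are taken on open sets with nearly the prescribed proportions. The changes in $Dv$ and $\tau$ are bounded by $\|h'\|_{L^\infty}+1$.

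We start from $v=0$, $\tau=-e_1$ and perform $l$ double splittings in $O$. For every $\epsilon>0$ this gives a scalar pair $(v_{\mathrm o},\tau_{\mathrm o})$ and disjoint open sets $U,W\subset O$ such that
\begin{equation}
\begin{gathered}
\tau_{\mathrm o}=\alpha(Dv_{\mathrm o})\ \text{in }U,\qquad\text{the state is }[\lambda_l,-\mu_l]\text{ in }W,\qquad\tau_{\mathrm o}=-e_1\ \text{in }\Omega\setminus O,\\
\big||W|-\vartheta_l|O|\big|\leq\epsilon,\quad|O\setminus(U\cup W)|\leq\epsilon,\quad|v_{\mathrm o}|\leq\epsilon,\quad|Dv_{\mathrm o}|+|\tau_{\mathrm o}|\leq C_l.
\end{gathered}\label{osc}
\end{equation}
The constant $C_l$ does not depend on $\epsilon$. Since $\int_\Omega\tau_{\mathrm o}\cdot Dv_{\mathrm o}\,dx=0$ and $\alpha(\xi)\cdot\xi\geq|\xi|^p$, for $\epsilon$ small in terms of $l$ we also have
\begin{equation}
\int_U|Dv_{\mathrm o}|^p\,dx\leq\lambda_l\mu_l|W|+C_l^2\epsilon\leq2\Pi. \label{Lp}
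\end{equation}
On the small set $W$ the cost is small, but the power is negative, with integral close to $-\Pi$. Steps 2--4 cancel this power by means of further components.

\medbreak
\textit{Step 2:} Radial pairs and the source. Let $g,h$ be Lipschitz functions with compact support in $O$. For $i=1,\dots,n$ put
\[
v^i=h\,x_i,\qquad\tau^i=\big(x\cdot Dg+(n-1)g\big)e_i-g_{x_i}\,x.
\]
The $m$-th entry of $\tau^i$ is $\sum_{m'}\partial_{x_{m'}}\big[g(x_{m'}\delta_{mi}-x_m\delta_{m'i})\big]$. The bracket is antisymmetric in $m,m'$, so $\tau^i$ is divergence free. Moreover $\sum_iv^i\tau^i=(n-1)gh\,x$.

Let $0<r<\rho$, $K>0$, $0<\eta\leq1$ and $d_r(x)=\max\{|x|,r\}$. Let $\psi$ be a Lipschitz function that vanishes outside $B_\rho$. Choose a cut-off function $\chi$ with $\mathbf{1}_{B_\rho}\leq\chi\leq\mathbf{1}_{B_{(1+\eta)\rho}}$ and $|D\chi|\leq2/(\eta\rho)$. Take
\[
g=\chi\,(Kd_r^{-n})^{s/q'},\qquad h=\frac\psi{(n-1)g}\ \text{ in }B_\rho,\qquad h=0\ \text{ elsewhere}.
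\]
By (\ref{prod}) and the identity $1-s/q'=s/p$, the resulting pair satisfies
\begin{equation}
\tau\cdot Dv=\dv(\psi x),\qquad
\mathcal{E}(v,\tau)\leq C_\eta(Kd_r^{-n})^s\Big(1+\frac{|\psi|+|x||D\psi|}{Kd_r^{-n}}\Big)^p, \label{rad}
\end{equation}
and it vanishes outside $B_{(1+\eta)\rho}$.

Fix a radial function $0\leq\phi\in C_c^\infty(B_1)$ with integral $1$, and let $\phi_r(x)=r^{-n}\phi(x/r)$. The function
\[
\psi_{r,\rho}(x)=\int_0^1\phi_r(tx)\,t^{n-1}dt-\frac1{n|B_1|\max\{|x|,\rho\}^n}
\]
vanishes outside $B_\rho$ and is independent of $r$ outside $B_r$. It satisfies
\begin{equation}
\dv(\psi_{r,\rho}\,x)=\phi_r-\frac{\mathbf{1}_{B_\rho}}{|B_\rho|},\qquad|\psi_{r,\rho}|+|x||D\psi_{r,\rho}|\leq Cd_r^{-n}. \label{psi}
\end{equation}

The \textit{source} $(v_{\mathrm s},\tau_{\mathrm s})$ is the pair obtained with $K=\eta=1$, $\rho=R/3$ and
\[
\psi=\Pi\,\psi_{r,\rho}+\Lambda\,(d_r^{-ns}-\rho^{-ns})^+,
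\]
where $\Lambda>0$ will be fixed below. By (\ref{rad}) and (\ref{psi}),
\begin{equation}
\tau_{\mathrm s}\cdot Dv_{\mathrm s}=\Pi\phi_r+f_r,\qquad\mathcal{E}(v_{\mathrm s},\tau_{\mathrm s})+|f_r|\leq C_\Lambda|x|^{-ns}\in L^1(\Omega). \label{src}
\end{equation}
Outside $B_r$ the source coincides with functions $(v_*,\tau_*)$, defined for $x\neq0$ and independent of $r$. As $x\to0$ we have $|x|^{ns}\tau_*\cdot Dv_*\to n(1-s)\Lambda$. On the other hand, (\ref{rad}) shows that $\limsup_{x\to0}|x|^{ns}\mathcal{E}(v_*,\tau_*)$ is bounded independently of $\Lambda$.

For a matrix $\xi$ with rows $\xi^i$, let $S(\xi)$ be the matrix with rows $|\xi^i|^{p-2}\xi^i$. Put $\beta_*=\tau_*-S(Dv_*)$. Since $(p-1)q'\leq p$, we have $|\beta_*|^{q'}\leq C(1+\mathcal{E}(v_*,\tau_*))$. We can therefore fix $\Lambda$ large, and then $r_0$ small, so that
\begin{equation}
\kappa_*:=\beta_*\cdot Dv_*\geq1+|\beta_*|^{q'}\qquad\text{for }0<|x|<r_0. \label{diss}
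\end{equation}

\medbreak
\textit{Step 3:} Carrying the power from the source to $W$. Let $0<\eta<\frac1{n+1}$. By Vitali's covering theorem there are finitely many balls $B^i=B_{\rho_i}(z_i)$ such that the closed concentric balls of radii $(1+\eta)\rho_i$ are disjoint and contained in $W$, and such that $B=\bigcup_iB^i$ satisfies
\[
|W\setminus B|\leq(n+1)\eta|W|.
\]
Let $\Pi_i=\Pi|B^i|/|B|$, and let $r$ be smaller than all the radii. Apply Step 2 around each $z_i$, with $K=\Pi_i$ and $\psi=-\Pi_i\psi_{r,\rho_i}$. The supports are disjoint, so the sum is a pair $(v_{\mathrm c},\tau_{\mathrm c})$ with $n$ components. It vanishes outside $W$, and
\begin{equation}
\begin{aligned}
\tau_{\mathrm c}\cdot Dv_{\mathrm c}&=\frac\Pi{|B|}\mathbf{1}_B-\sum_i\Pi_i\phi_r(x-z_i),\\
\int_\Omega\mathcal{E}(v_{\mathrm c},\tau_{\mathrm c})\,dx&\leq C_\eta\sum_i\Pi_i^s|B^i|^{1-s}\leq C_\eta\Pi^s|W|^{1-s}.
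\end{aligned}\label{col}
\end{equation}

Next let $\Sigma$ be the union of the segments joining $0$ to the points $z_i$, and let $\Sigma_r$ be its $r$-neighbourhood. For small $r$ we have $\Sigma_{2r}\subset\subset O$ and $|\Sigma_{2r}|\leq C_\Sigma r^{n-1}$. The vector field
\[
J(x)=-\sum_i\Pi_i\,z_i\int_0^1\phi_r(x-tz_i)\,dt
\]
vanishes outside $\Sigma_r$ and satisfies $|J|+r|DJ|\leq Cr^{1-n}$. Choose $\chi$ with $\mathbf{1}_{\Sigma_r}\leq\chi\leq\mathbf{1}_{\Sigma_{2r}}$ and $|D\chi|\leq2/r$. For each $m\in\{1,\dots,n\}$ choose an index $m'\neq m$. For $\varsigma\in\{0,\frac\pi2\}$ set
\begin{gather*}
v^{m,\varsigma}=r^{ns/q'}J_m\cos\Big(\frac{x_{m'}}r+\varsigma\Big),\qquad\tau^{m,\varsigma}=\beta_{x_{m'}}e_m-\beta_{x_m}e_{m'},\\
\text{where}\quad\beta=r^{1-ns/q'}\chi\,\sin\Big(\frac{x_{m'}}r+\varsigma\Big).
\end{gather*}
These are the $2n$ components of a pair $(v_{\mathrm t},\tau_{\mathrm t})$ that vanishes outside $\Sigma_{2r}$. We have $\sum v^{m,\varsigma}\tau^{m,\varsigma}=J$ and $\mathcal{E}(v_{\mathrm t},\tau_{\mathrm t})\leq Cr^{-ns}$. Therefore
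\begin{equation}
\tau_{\mathrm t}\cdot Dv_{\mathrm t}=\sum_i\Pi_i\phi_r(x-z_i)-\Pi\phi_r,\qquad
\int_\Omega\mathcal{E}(v_{\mathrm t},\tau_{\mathrm t})\,dx\leq C_\Sigma\,r^{n-1-ns}. \label{tube}
\end{equation}
By (\ref{s}), this cost tends to $0$ with $r$. This is the only place where we use that (\ref{gap}) fails, rather than just $p<q$.

\medbreak
\textit{Step 4:} The complete pair. Let
\[
v=(v_{\mathrm o},v_{\mathrm c},v_{\mathrm t},v_{\mathrm s}),\qquad\tau=(\tau_{\mathrm o},\tau_{\mathrm c},\tau_{\mathrm t},\tau_{\mathrm s}),\qquad E=(O\setminus U)\cup\Sigma_{2r}.
\]
This pair has $4n+1$ components. When we add the powers in (\ref{src}), (\ref{col}) and (\ref{tube}), all the terms containing $\phi_r$ cancel:
\[
\tau\cdot Dv=\tau_{\mathrm o}\cdot Dv_{\mathrm o}+\frac\Pi{|B|}\mathbf{1}_B+f_r.
\]
On $W$ the first term equals $-\lambda_l\mu_l$, and
\[
\int_W\Big|\frac\Pi{|B|}\mathbf{1}_B-\lambda_l\mu_l\Big|\,dx\leq\big|\Pi-\lambda_l\mu_l|W|\big|+2(n+1)\eta\,\lambda_l\mu_l|W|.
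\]
Put $\kappa=1+\mathcal{E}(v,\tau)+|\tau\cdot Dv|$. Combining the last inequality with (\ref{osc}), (\ref{src}), (\ref{col}) and (\ref{tube}), we obtain
\begin{align*}
\int_E\kappa\,dx\leq{}&|W|(1+\lambda_l^p+\mu_l^{q'})+C_l'\big(\epsilon+|\Sigma_{2r}|\big)+C\int_E|x|^{-ns}dx+C_\eta|W|^{1-s}\\
&+C_\Sigma\,r^{n-1-ns}+\big|\Pi-\lambda_l\mu_l|W|\big|+2(n+1)\eta\,\lambda_l\mu_l|W|,
\end{align*}
where $C_l'$ depends only on $C_l$, $p$ and $q$. By (\ref{stair}), the right hand side is as small as we wish if we choose, in this order, $\eta$ small, $l$ large, $\epsilon$ small, the balls $B^i$, and $r$ small.

For every $j\in\mathbb{N}$ we fix in this way a pair $(v_j,\tau_j)$, a set $E_j\subset O$ and a function $\kappa_j$ such that (\ref{Lp}) holds and
\begin{equation}
|E_j|\leq\int_{E_j}\kappa_j\,dx\leq2^{-j},\qquad|v_j^1|\leq2^{-j}. \label{small}
\end{equation}

\medbreak
\textit{Step 5:} The fields $A_j$. Let $\Phi(t)=\min\{|t|,1\}^{q-1}\,\mathrm{sgn}\,t$. For a matrix $\beta$ and a positive number $\kappa\geq|\beta|^{q'}$, define
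\[
T_{\beta,\kappa}(\xi)=\Phi\Big(\frac{\beta\cdot\xi}\kappa\Big)\beta.
\]
This is the gradient of a convex function. Since $t\Phi(t)\geq|\Phi(t)|^{q'}$, it satisfies
\begin{equation}
|T_{\beta,\kappa}(\xi)|\leq|\beta|,\qquad|T_{\beta,\kappa}(\xi)|^{q'}\leq T_{\beta,\kappa}(\xi)\cdot\xi. \label{T}
\end{equation}

Write $\xi=(\xi_{\mathrm o},\xi_{\mathrm c},\xi_{\mathrm t},\xi_{\mathrm s})$ according to the four groups of rows, and let $\xi_{\mathrm o,1}$ be the first entry of the row $\xi_{\mathrm o}$. For $L\in(0,\infty]$ put $F_L=(F_{\mathrm o},0,0,F_{\mathrm s})$, where
\[
F_{\mathrm o}=\begin{cases}-\min\{\xi_{\mathrm o,1}^-,L\}^{q-1}e_1&\text{in }O,\\-e_1&\text{in }\Omega\setminus O,\end{cases}
\qquad
F_{\mathrm s}=\begin{cases}T_{\beta_*,\kappa_*}(\xi_{\mathrm s})&\text{if }|x|<r_0,\\\beta_*&\text{if }|x|\geq r_0.\end{cases}
\]
With $L_j=j+\|Dv_j\|_{L^\infty}$, we define
\[
A_\infty=S(\xi)+F_\infty(x,\xi),\qquad
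A_j=\begin{cases}S(\xi)+F_{L_j}(x,\xi)&\text{if }x\notin E_j,\\S(\xi)+T_{\tau_j(x),\kappa_j(x)}(\xi)&\text{if }x\in E_j.\end{cases}
\]
These fields are gradients of strictly convex functions of $\xi$, and they coincide outside $O$. Each term added to $S$ is either bounded by a fixed constant or satisfies the second inequality in (\ref{T}); for $F_{\mathrm s}$ we use (\ref{diss}). Since $(p-1)q'\leq p$, inequality (\ref{class}) holds with constants independent of $j$. By (\ref{small}), almost every $x$ lies in only finitely many $E_j$. This proves (a).

To prove (b), note that $A_j-S$ is bounded for each finite $j$, because $E_j$ contains a neighbourhood of the origin. Hence the flux of a weak solution $w$ is in $L^{p'}$, and we may test with $w-v_j$. Since $\tau_j$ is bounded and divergence free,
\begin{equation}
\int_\Omega\big(A_j(x,Dw)-\tau_j\big)\cdot(Dw-Dv_j)\,dx=0. \label{test}
\end{equation}
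Outside $E_j$ we have $A_j(x,Dv_j)=\tau_j$. This follows from (\ref{osc}) and from the identity $T_{\beta_*,\kappa_*}(Dv_*)=\beta_*$. So outside $E_j$ the integrand in (\ref{test}) is at least
\[
\mathcal{D}:=\big(S(Dw^1)-S(Dv_j^1)\big)\cdot(Dw^1-Dv_j^1)\geq0.
\]
On $E_j$ put $t=\tau_j\cdot Dw/\kappa_j$. Since $(\Phi(t)-1)t\geq-1$, the integrand there is
\[
S(Dw)\cdot(Dw-Dv_j)+(\Phi(t)-1)(\kappa_jt-\tau_j\cdot Dv_j)\geq c\,|Dw-Dv_j|^p-C\kappa_j.
\]
Thus (\ref{small}) and (\ref{test}) give
\[
\int_{\Omega\setminus E_j}\mathcal{D}\,dx+\int_{E_j}|Dw-Dv_j|^p\,dx\leq C\,2^{-j}.
\]
For every $\delta>0$, homogeneity and compactness give $|Dw^1-Dv_j^1|^p\leq\delta|Dv_j^1|^p+C_\delta\mathcal{D}$. Using (\ref{Lp}), we conclude that
\[
\int_\Omega|Dw^1-Dv_j^1|^p\,dx\leq2\Pi\delta+C_\delta\,2^{-j}.
\]
Poincar\'e's inequality and the bound $|v_j^1|\leq2^{-j}$ now give (b).

To prove (c), suppose that $w^1=0$ a.e.\ in $O$. The first row of the flux is then $0$ in $O$ and $S(Dw^1)-e_1$ outside $O$, so it belongs to $L^{p'}$. Testing with $w^1$, we get $\int_\Omega|Dw^1|^p\,dx=\int_\Omega w^1_{x_1}\,dx=0$. Hence $w^1\equiv0$, and the equation reads $\partial_{x_1}\mathbf{1}_{\Omega\setminus O}=0$ in $\Omega$, which is false. Lemma \ref{loss} is proved.

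\medbreak
\textit{Step 6:} The system. Let $\mathcal{G}(x,x')$ be the Green function of $-\Delta$ in $\Omega$. By its explicit formula, $\mathcal{G}_{x_1}>0$ and $\mathcal{G}_{x_1'}<0$ at $(x,x')=(0,e_1/2)$. Put
\[
O=B_R(0),\qquad O_1=B_{2R}(0),\qquad O_2=B_{2R}(e_1/2).
\]
Fix $R<\frac18$ so small that, on $O_1\times O_2$, both $\mathcal{G}_{x_1}$ and $-\mathcal{G}_{x_1'}$ are positive and the latter varies by at most a factor $2$. Choose nonzero functions $\chi_i\in C_c^\infty(O_i)$ with $0\leq\chi_i\leq1$ and $\chi_1=1$ on $O$.

For $\xi\in\mathbb{R}^n$, let $A_0(\xi)=\xi$ if $|\xi|\leq1$ and $A_0(\xi)=|\xi|^{p-2}\xi$ otherwise. We need two facts about the unique solution $z\in W_0^{1,p}(\Omega)$ of
\[
\dv\big(A_0(Dz)-H\big)=0,\qquad|H|\leq1.
\]
First, $z$ is bounded in $W^{1,p}(\Omega)$ and, by De Giorgi's theorem \cite[Chapter 7]{Gi}, in $C^{0,\nu}(\overline{O_1})$ for some $\nu\in(0,1)$, uniformly in $H$. Testing with $z$ shows that $Dz\to0$ in $L^1$ as $\|H\|_{L^1}\to0$. By compactness there is an increasing function $\omega$, with $\omega(0^+)=0$, such that
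\begin{equation}
\sup_{O_1}|z|\leq\omega(\|H\|_{L^1}). \label{mod}
\end{equation}
Second, suppose that $\|H\|_{C^{0,\nu}(\overline\Omega)}$ is smaller than a fixed constant. By Schauder's estimates \cite[Theorems 8.33 and 8.34]{GT}, the solution of $\Delta z=\dv H$ with zero boundary values has $|Dz|\leq1$. By uniqueness it is then the solution of the nonlinear equation as well.

Take the fields $A_j$ of Lemma \ref{loss}. Passing to a subsequence, we may assume that $\omega(\varepsilon_j)\leq4^{-j}$. Let
\[
I_j=[4^{-j},\,2\cdot4^{1-j}],\qquad j\geq1.
\]
Intervals whose indices have the same parity are disjoint. Every interval $[t_0,2t_0]$ with $0<t_0\leq1$ lies in some $I_j$. For $c\in\{1,2\}$ we define a field $A^{(c)}(x,t,\xi)$, even in $t\in\mathbb{R}$, as follows. It equals $A_j$ for $t\in I_j$ with $j\equiv c\pmod2$, and it is affine in $t$ between two consecutive such intervals. It equals $A_c$ to the right of $I_c$, and $A_\infty$ at $t=0$. By (a), $A^{(c)}$ is a Carath\'eodory field. Strict convexity and (\ref{class}) are preserved by convex combinations.

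The unknown is $u=(w_1,w_2,z_1,z_2,y_1,y_2,t)$, where $w_1,w_2$ have $4n+1$ components each and the other five are scalar. The system is, for $c=1,2$,
\begin{align}
&\dv A^{(c)}(x,t,Dw_c)=0, \label{s1}\\
&\dv\big(A_0(Dz_c)-\mathbf{1}_O\min\{1,|w_c^1|\}\,e_1\big)=0, \label{s2}\\
&\dv\big(A_0(Dy_c)-\epsilon_0\chi_1\min\{1,(|z_c|-|t|)^+\}\,e_1\big)=0, \label{s3}\\
&\dv\big(A_0(Dt)+\epsilon_0\chi_2\min\{1,|y_1|,|y_2|\}\,e_1\big)=0. \label{s4}
\end{align}
The constant $\epsilon_0\in(0,1]$ is fixed in the next step. This is a system $\dv a(x,u,Du)=0$ of $8n+7$ equations. Its field is the gradient of a strictly convex function of $\xi$ and satisfies (\ref{class}). For larger $N$ we add uncoupled $p$-Laplace equations.

\medbreak
\textit{Step 7:} There is no weak solution. Suppose that $u$ is one. By the first fact in Step 6, $z_1$, $z_2$ and $t$ are bounded in $C^{0,\nu}(\overline{O_1})$ by a constant independent of $u$ and $\epsilon_0$. We can therefore fix $\epsilon_0$ in advance so small that the second fact applies to (\ref{s3}). Then $|Dy_c|\leq1$, so the second fact also applies to (\ref{s4}) if $\epsilon_0$ is small enough. In particular $|t|\leq1$, and
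\begin{align}
y_c(x')&=\epsilon_0\int_{O_1}\chi_1\min\{1,(|z_c|-|t|)^+\}\,\mathcal{G}_{x_1}(x,x')\,dx,&&x'\in O_2, \label{y}\\
t(x)&=\epsilon_0\int_{O_2}\chi_2\min\{1,|y_1|,|y_2|\}\,\big(-\mathcal{G}_{x_1'}(x,x')\big)\,dx',&&x\in O_1. \label{t}
\end{align}
By (\ref{t}), either $t\equiv0$ on $O_1$, or $0<\sup_{O_1}t\leq2\inf_{O_1}t$.

Suppose first that $t\equiv0$ on $O_1$. Since the fields $A_j$ coincide outside $O$, both $w_1$ and $w_2$ solve $\dv A_\infty(x,Dw)=0$. By (c), neither of the functions $g_c=\mathbf{1}_O\min\{1,|w_c^1|\}$ vanishes identically. If $z_c$ vanished on $O$, testing (\ref{s2}) with $z_c$ would give $z_c\equiv0$, and hence $\partial_{x_1}g_c=0$ in $\Omega$. This is impossible for a nonzero function with compact support. So neither $z_1$ nor $z_2$ vanishes identically on $O$. By (\ref{y}), $y_1$ and $y_2$ are positive on $O_2$. By (\ref{t}), $t>0$ on $O_1$, a contradiction.

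Suppose now that $0<\sup_{O_1}t\leq2\inf_{O_1}t$. Then $t(O_1)\subset I_j$ for some $j$. Let $c\in\{1,2\}$ have the parity of $j$. Then $w_c$ solves $\dv A_j(x,Dw)=0$. By (b) and (\ref{mod}),
\[
|z_c|\leq\omega(\varepsilon_j)\leq4^{-j}\leq t\qquad\text{on }O_1.
\]
By (\ref{y}), $y_c=0$ on $O_2$. By (\ref{t}), $t\equiv0$ on $O_1$, again a contradiction. This proves Theorem \ref{thN}.

\begin{thebibliography}{99}

\bibitem{ABO} \textsc{B. Andreianov, M. Bendahmane, S. Ouaro:} Structural stability for variable exponent elliptic problems, II: The $p(u)$-Laplacian and coupled problems, Nonlinear Anal., \textbf{72} (2010), 4649--4660.

\bibitem{BS} \textsc{P. Bella, M. Sch\"affner:} On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth, Anal. PDE, \textbf{13} (2020), 2241--2257.

\bibitem{BM} \textsc{L. Boccardo, F. Murat:} Almost everywhere convergence of the gradients of solutions to elliptic and parabolic equations, Nonlinear Anal., \textbf{19} (1992), 581--597.

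\bibitem{BC} \textsc{M. Briane, J. Casado-D\'{\i}az:} A new div-curl result. Applications to the homogenization of elliptic systems and to the weak continuity of the Jacobian, J. Differential Equations, \textbf{260} (2016), 5678--5725.

\bibitem{BGKS} \textsc{M. Bul\'{\i}\v{c}ek, P. Gwiazda, M. Kalousek, A. \'Swierczewska-Gwiazda:} Existence and homogenization of nonlinear elliptic systems in nonreflexive spaces, arXiv:1801.07590.

\bibitem{CO} \textsc{M. Chipot, H.B. de Oliveira:} Some results on the $p(u)$-Laplacian problem, Math. Ann., \textbf{375} (2019), 283--306.

\bibitem{CGSW} \textsc{I. Chlebicka, P. Gwiazda, A. \'Swierczewska-Gwiazda, A. Wr\'oblewska-Kami\'nska:} Partial Differential Equations in Anisotropic Musielak-Orlicz Spaces, Springer, 2021.

\bibitem{CMM} \textsc{G. Cupini, P. Marcellini, E. Mascolo:} The Leray-Lions existence theorem under general growth conditions, arXiv:2309.15811.

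\bibitem{DM} \textsc{M. Degiovanni, M. Marzocchi:} On the Euler-Lagrange equation for functionals of the calculus of variations without upper growth conditions, SIAM J. Control Optim., \textbf{48} (2009), 2857--2870.

\bibitem{DHM} \textsc{G. Dolzmann, N. Hungerb\"uhler, S. M\"uller:} Non-linear elliptic systems with measure-valued right hand side, Math. Z., \textbf{226} (1997), 545--574.

\bibitem{ELM} \textsc{L. Esposito, F. Leonetti, G. Mingione:} Sharp regularity for functionals with $(p,q)$ growth, J. Differential Equations, \textbf{204} (2004), 5--55.

\bibitem{EG} \textsc{L.C. Evans, R.F. Gariepy:} Measure Theory and Fine Properties of Functions, CRC Press, 1992.

\bibitem{Fa} \textsc{D. Faraco:} Milton's conjecture on the regularity of solutions to isotropic equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, \textbf{20} (2003), 889--909.

\bibitem{FM} \textsc{I. Fonseca, J. Mal\'y:} Relaxation of multiple integrals below the growth exponent, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, \textbf{14} (1997), 309--338.

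\bibitem{FJM} \textsc{G. Friesecke, R.D. James, S. M\"uller:} A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, Comm. Pure Appl. Math., \textbf{55} (2002), 1461--1506.

\bibitem{GT} \textsc{D. Gilbarg, N.S. Trudinger:} Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.

\bibitem{Gi} \textsc{E. Giusti:} Direct Methods in the Calculus of Variations, World Scientific, 2003.

\bibitem{Gossez} \textsc{J.P. Gossez:} Nonlinear elliptic boundary value problems for equations with rapidly (or slowly) increasing coefficients, Trans. Amer. Math. Soc., \textbf{190} (1974), 163--205.

\bibitem{HaS} \textsc{P. Hartman, G. Stampacchia:} On some non-linear elliptic differential-functional equations, Acta Math., \textbf{115} (1966), 271--310.

\bibitem{HS} \textsc{J. Hirsch, M. Sch\"affner:} Growth conditions and regularity, an optimal local boundedness result, Commun. Contemp. Math., \textbf{23} (2021), 2050029.

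\bibitem{KK} \textsc{L. Koch, J. Kristensen:} On the validity of the Euler-Lagrange system without growth assumptions, arXiv:2203.00333.

\bibitem{LL} \textsc{J. Leray, J.L. Lions:} Quelques r\'esultats de Vi\v{s}ik sur les probl\`emes elliptiques non lin\'eaires par les m\'ethodes de Minty-Browder, Bull. Soc. Math. France, \textbf{93} (1965), 97--107.

\bibitem{Lions} \textsc{J.L. Lions:} Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires, Dunod, Paris, 1969.

\bibitem{Ma} \textsc{P. Marcellini:} Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions, J. Differential Equations, \textbf{90} (1991), 1--30.

\bibitem{MS} \textsc{S. Modena, L. Sz\'ekelyhidi Jr.:} Non-uniqueness for the transport equation with Sobolev vector fields, Ann. PDE, \textbf{4} (2018), Paper No. 18.

\bibitem{Mu} \textsc{S. M\"uller:} Variational models for microstructure and phase transitions, Lecture Notes in Math., \textbf{1713}, Springer, 1999, 85--210.

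\bibitem{Zh09} \textsc{V.V. Zhikov:} On the technique for passing to the limit in nonlinear elliptic equations, Funct. Anal. Appl., \textbf{43} (2009), 96--112.

\bibitem{Zh11} \textsc{V.V. Zhikov:} On variational problems and nonlinear elliptic equations with nonstandard growth conditions, J. Math. Sci., \textbf{173} (2011), 463--570.

\bibitem{ZP} \textsc{V.V. Zhikov, S.E. Pastukhova:} Lemmas on compensated compactness in elliptic and parabolic equations, Proc. Steklov Inst. Math., \textbf{270} (2010), 104--131.

\end{thebibliography}
\end{document}
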